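\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Collapsing and finiteness]
{Collapsing and finiteness for K\"ahler manifolds with a lower bound on
holomorphic bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider compact K\"ahler manifolds with holomorphic bisectional curvature
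bounded below and diameter bounded above, with no assumption on the volume.
We show that such a manifold is an iterated Fano fibration over a base with
Ricci curvature bounded below and bounded diameter. If some Chern number is
nonzero then the base is noncollapsed, and lies in one of finitely many
deformation classes. We deduce finiteness theorems for the original manifold.
\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

Lott developed a comparison geometry for K\"ahler manifolds whose holomorphic
bisectional curvature is bounded below by $K$, written $BK \ge K$ \cite{Lott}.
His results on limit spaces, like those of Lee and Tam \cite{LT}, assume a
lower volume bound. As he points out, they have no direct analog in the
collapsing case \cite[Section 4]{Lott}. The purpose of this paper is to
recover a noncollapsed space from a collapsed one.

Let ${\mathcal M}(n,D)$ be the class of compact connected K\"ahler manifolds
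$(M,\omega)$ of complex dimension $n$ with $BK \ge -1$ and $\diam \le D$.
There are two evident ways to collapse in this class. One can take a product
with a small torus, or with a small projective space. In the first case all
Chern numbers vanish. The main result says that if some Chern number is
nonzero, then the collapse can be removed by contracting Fano fibers.

By a {\em Fano fibration} we mean a holomorphic submersion of compact
connected K\"ahler manifolds whose fibers are Fano manifolds of positive
dimension. A point is given volume one.

\begin{theorem} \label{main}
There is some $C = C(n,D) < \infty$ with the following property. Given
$(M,\omega) \in {\mathcal M}(n,D)$, there are Fano fibrations
\begin{equation} \label{tower}
M = X_0 \rightarrow X_1 \rightarrow \cdots \rightarrow X_k = B,
\qquad 0 \le k \le n,
\end{equation}
with composition $\Pi$, and a K\"ahler metric $\omega_B$ on $B$, so that
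\begin{enumerate}
\item The Ricci curvature of $\omega_B$ is at least $-1$, and
$\diam(B,\omega_B) \le C$.
\item Every Chern number of $M$ is at most $C \vol(B,\omega_B)$ in absolute value.
\item The classes $C[\omega_B] \pm c_1(B)$ and $C[\omega] - \Pi^*[\omega_B]$ are nef.
\end{enumerate}
\end{theorem}

The maps in (\ref{tower}) need not be Riemannian submersions, so O'Neill's
formula does not apply, and we do not claim that $B$ inherits a bound on its
bisectional curvature. The Ricci bound is enough, however, to apply the recent
finiteness theorem of Dai and Liu \cite{DL}. Let ${\mathcal M}^*(n,D)$ consist
of the elements of ${\mathcal M}(n,D)$ that have a nonzero Chern number. It
contains those with nonzero Euler characteristic, and those that are
rationally connected.

\begin{theorem} \label{fin}
As $M$ ranges over ${\mathcal M}^*(n,D)$, the following hold.
\begin{enumerate}
\item The base $B$ and the fibers in (\ref{tower}) lie in finitely many
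complex deformation classes.
\item Only finitely many fundamental groups occur.
\item $M$ has a Morse function with at most $C(n,D)$ critical points.
\item Among the simply connected $M$, only finitely many integral homology
groups occur.
\end{enumerate}
\end{theorem}

In several cases we obtain the finiteness of $M$ itself.

\begin{theorem} \label{full}
Each of the following collections contains finitely many diffeomorphism types.
\begin{enumerate}
\item The $M \in {\mathcal M}(n,D)$ for which $K_B$ or $-K_B$ is ample.
\item The $M \in {\mathcal M}^*(n,D)$ with $b_2(B) \le 1$.
\item The $M \in {\mathcal M}^*(n,D)$ with $b_2(M) \le 2$.
\item All of ${\mathcal M}^*(3,D)$.
\end{enumerate}
The first three contain finitely many complex deformation classes.
\end{theorem}

The Riemannian analog of part (4) is false. Totaro found nonnegatively curved
simply connected $6$-manifolds, of positive Euler characteristic, with
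infinitely many rational cohomology rings \cite{Totaro}. The finiteness
theorems of Grove-Petersen-Wu \cite{GPW} and Dai-Liu \cite{DL} assume a lower
volume bound. Fang and Rong removed the volume bound for symplectic manifolds
with finite fundamental group, but under two-sided sectional curvature bounds
\cite{FR}. The algebraic model for (\ref{tower}) is the
Demailly-Peternell-Schneider theory of nef tangent bundles \cite{DPS}.

It is natural to expect that all of ${\mathcal M}(n,D)$ contains only finitely
many deformation classes. We do not prove this. Remark \ref{open} says what is
missing.

The paper is organized as follows. Section \ref{sect2} lists the results that
we quote. In Section \ref{sect3} we introduce {\em controlled pairs}, a
potential-theoretic substitute for Ricci and diameter bounds, and show
\begin{itemize}
\item An element of ${\mathcal M}(n,D)$ gives a controlled pair.
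\item A controlled pair gives a K\"ahler metric with Ricci curvature bounded
below and bounded diameter.
\end{itemize}
Section \ref{sect4} is about Fano fibrations. We show
\begin{itemize}
\item A controlled pair descends to the base of a Fano fibration. This is the
main new point.
\item A contraction whose rational curves of low degree are free is a Fano
fibration.
\item The volume of the base bounds the volume of the total space.
\end{itemize}
Theorem \ref{main} is proved in Section \ref{sect5}. Theorems \ref{fin} and
\ref{full} are proved in Section \ref{sect6}.

\section{Some facts from complex geometry} \label{sect2}

Put $dd^c = \frac{\sqrt{-1}}{2\pi} \partial \overline{\partial}$. If $\mu$ is a
smooth positive volume form on $X$ then $\Ric(\mu) = - dd^c \log \mu$
represents $c_1(X)$. For a K\"ahler form $\eta$, we write $\Ric(\eta)$ for the
Ricci form of its volume form in this normalization. Given $(1,1)$-classes, we
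write $\gamma \le \gamma'$ if $\gamma' - \gamma$ is nef. If $\theta$ is a real
$(1,1)$-form then a {\em $\theta$-psh function} is a smooth function $\psi$
with $\theta + dd^c \psi \ge 0$. A holomorphic map $u : \C P^1 \rightarrow X$
is {\em free} if $u^* TX$ is nef. Its {\em degree} is $c_1(X) \cdot u$.

We use the following results.

\begin{enumerate}
\item[(F1)] {\em Cone and base-point-free theorems}
\cite[Theorems 1.3 and 1.4]{HX}. Let $X$ be a compact K\"ahler manifold, let
$\beta$ be a K\"ahler class and let $t > 0$. Suppose that
$\alpha = \beta - t c_1(X)$ is nef but not K\"ahler. Then
$\alpha = f^* \beta'$, where $f : X \rightarrow Y$ is a holomorphic surjection
with connected fibers onto a normal compact K\"ahler space, and $\beta'$ is a
K\"ahler class. In the dual of the nef cone, the face annihilated by $\alpha$
is nonzero and is spanned by rational curves with degree in $(0, 2\dim X]$.

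\item[(F2)] {\em Positivity of direct images} \cite{Be,BP},
\cite[Theorem 21.1]{HPS}. Let $\pi : X \rightarrow Y$ be a projective
submersion of complex manifolds with connected fibers. A possibly singular
metric $e^{-\phi}$ on $-K_{X/Y}$ defines a measure on each fiber. If it has
nonnegative curvature and the measures are finite, then
$- \log \int_{\pi^{-1}(y)} e^{-\phi}$ agrees almost everywhere with a
plurisubharmonic function of $y$.

\item[(F3)] {\em Fano manifolds} \cite{KMM}. Fano manifolds of dimension at
most $n$ form a bounded family and are simply connected. There is some
$N = N(n) \ge 2n$ so that two general points of any of them are joined by a
rational curve of degree at most $N$. A smooth projective family of Fano
manifolds over $\C P^1$ has a section \cite{GHS}.

\item[(F4)] {\em Global stability} \cite{Pereira}. If a nonsingular holomorphic
foliation of a compact K\"ahler manifold has a compact leaf with finite
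holonomy, then every leaf is compact with finite holonomy.

\item[(F5)] {\em Matsusaka's theorem} \cite{KM}. Projective manifolds $X$ of
dimension $m$ with an ample line bundle $L$, for which $L^m$ and
$|K_X \cdot L^{m-1}|$ are bounded, form a bounded family. A bounded multiple
of $L$ is very ample.

\item[(F6)] {\em Noncollapsed finiteness}
\cite[Theorem 1.8 and Corollary 1.9]{DL}. Compact K\"ahler manifolds of a fixed
dimension, with Ricci curvature and volume bounded below and diameter bounded
above, lie in finitely many complex deformation classes, and hence in finitely
many oriented diffeomorphism types.
\end{enumerate}

Fact (F6) is not used in the proof of Theorem \ref{main}.

\section{Controlled pairs} \label{sect3}

\begin{definition} \label{controlled}
Let $X$ be a compact K\"ahler manifold. Let $\theta$ be a smooth closed real
$(1,1)$-form whose class is K\"ahler, and let $\mu$ be a smooth positive volume
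form of total mass one. Given $A, a, b > 0$, the pair $(\theta,\mu)$ is
$(A,a,b)$-controlled if
\begin{equation} \label{c1}
\Ric(\mu) + A \theta \ge 0
\end{equation}
and, for every $\theta$-psh function $\psi$,
\begin{equation} \label{c2}
\int_X e^{a (\sup \psi - \psi)} \: d\mu \le b.
\end{equation}
\end{definition}

The form $\theta$ is not required to be positive. This freedom is what allows
the notion to descend in Section \ref{sect4}.

\subsection{Exponential integrability}

The next proof starts with a version of the maximum principle argument in
Liu's three circle theorem \cite{Liu}.

\begin{proposition} \label{skoda}
There are $a, b > 0$, depending only on $n$ and $D$, so that if
$(M,\omega) \in {\mathcal M}(n,D)$ then (\ref{c2}) holds with $\theta = \omega$
and $\mu = \omega^n/\int_M \omega^n$.
\end{proposition}
\begin{proof}
Let $\psi$ be $\omega$-psh. There is a universal constant $C_1 > 0$ so that for
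all unit vectors $v$,
\begin{equation} \label{levi}
\Hess \psi(v,v) + \Hess \psi(Jv,Jv) \ge - C_1.
\end{equation}
Fix $p \in M$ and let $d$ be the distance from $p$. In the convention of
\cite{Lott}, the holomorphic sectional curvature is at least $-2$. Apply the
second variation formula to the field $\frac{s}{d} J\gamma'(s)$ along a minimal
geodesic $\gamma$. Away from $p$ and its cut locus, it gives
\begin{equation} \label{hess}
\Hess d \: (J \nabla d, J \nabla d) \le \frac{1}{d} + D.
\end{equation}
Define $h$ on $(0,2D]$, up to a constant, by
\[
h'(s) = \frac{e^{-Ds}}{s} \left( \Lambda - 2 C_1 \int_0^s \sigma e^{D\sigma}
\: d\sigma \right),
\]
where $\Lambda = \Lambda(D)$ is large enough that $h' > 0$. Then
$h' \le \Lambda/s$ and $h'' + (s^{-1} + D) h' = - 2C_1$.

We claim that $\psi - h(d)$ has no local maximum on $M - \{p\}$. Suppose that
$q$ is one. Let $\gamma$ be a minimal geodesic from $p$ to $q$, and put
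$d_\epsilon = \epsilon + d(\gamma(\epsilon), \cdot)$. Then $d_\epsilon \ge d$,
with equality at $q$, and $d_\epsilon$ is smooth near $q$. Hence
$\psi - h(d_\epsilon)$ also has a local maximum at $q$. By (\ref{levi}) and
(\ref{hess}), the trace of its Hessian on the span of $\gamma'$ and $J\gamma'$
is at least $C_1 - o(1)$ as $\epsilon \rightarrow 0$. This is a contradiction.

Given $r \in (0,D]$, let $S$ be the maximum of $\psi$ on the closed ball
$B_r = \overline{B}(p,r)$, attained at $x$. If $\{d \ge r\}$ is nonempty, the
claim shows that the maximum of $\psi - h(d)$ on it is attained where $d = r$.
Therefore
\[
w = S + \Lambda \log^+(d/r) - \psi
\]
is nonnegative on $M$.

Let $P_t$ be the heat semigroup. Since $\triangle \psi \ge -C$, we have
$P_{r^2} \psi(x) \ge S - Cr^2$. The Ricci curvature is bounded below, so the
Gaussian upper bound of \cite{LY} gives $P_{r^2}(\log^+(d/r))(x) \le C$. Thus
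$P_{r^2} w(x) \le C$. The Gaussian lower bound now gives
\begin{equation} \label{bmo}
\frac{1}{\mu(B_r)} \int_{B_r} (S - \psi) \: d\mu \le C.
\end{equation}
As $p$ and $r$ are arbitrary, the BMO norm of $\psi$ is bounded. The measure
$\mu$ is uniformly doubling, so the John-Nirenberg inequality \cite{CW} bounds
$\int_M \exp \left( a |\psi - \int_M \psi \: d\mu| \right) d\mu$ for a uniform
$a > 0$. Finally, (\ref{bmo}) with $r = D$ bounds
$\sup \psi - \int_M \psi \: d\mu$.
\end{proof}

\subsection{The metric of a controlled pair}

The use of an auxiliary Monge-Amp\`ere equation to bound a diameter comes from
Fu-Guo-Song \cite{FGS}. The version here needs neither a fixed background
metric nor an $L^\infty$-estimate.

\begin{proposition} \label{metric}
Let $(\theta,\mu)$ be an $(A,a,b)$-controlled pair on $X$, where
$\dim X = m > 0$. Then there is a K\"ahler form $\eta \in A[\theta]$ with
$\Ric(\eta) \ge - \eta$, whose diameter is bounded in terms of $m$, $a/A$ and
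$b$.
\end{proposition}
\begin{proof}
Put $V = \int_X (A\theta)^m$. By the Aubin-Yau theorem \cite{Yau}, there is a
smooth function $\phi$ with
\[
\eta = A\theta + dd^c \phi > 0, \qquad \eta^m = V e^{\phi} \mu.
\]
From (\ref{c1}), $\Ric(\eta) = \Ric(\mu) + A\theta - \eta \ge - \eta$.

Let $\nu = e^\phi \mu$ be the normalized volume measure of $\eta$. Jensen's
inequality gives $\int_X \phi \: d\mu \le 0$. Applying (\ref{c2}) to $\phi/A$
and using Jensen's inequality again, we get $\sup \phi \le C$. Hence
$\nu \le C \mu$.

Suppose that $\psi$ is $\eta$-psh, and put
$c_\psi = \sup(\phi + \psi) - \sup \phi$. Both $\phi/A$ and $(\phi + \psi)/A$
are $\theta$-psh, and
\[
|\psi - c_\psi| \le \big( \sup(\phi + \psi) - (\phi + \psi) \big) +
\big( \sup \phi - \phi \big).
\]
Then (\ref{c2}) and the Cauchy-Schwarz inequality give
\begin{equation} \label{twosided}
\int_X e^{\frac{a}{2A} |\psi - c_\psi|} \: d\nu \le C.
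\end{equation}

Fix $x \in X$ and put $v = \nu(B(x,1))$, where balls are taken with respect to
$\eta$. Choose a smooth function $f > 0$ with $\int_X f \: d\nu = 1$ and
$f \ge \frac{1}{2v}$ on $B(x,\frac12)$. By Yau's theorem \cite{Yau}, there is
an $\eta$-psh function $\psi$ with $(\eta + dd^c \psi)^m = f \eta^m$. The
arithmetic-geometric mean inequality gives
$\tr_\eta dd^c \psi \ge m f^{1/m} - m$.

By \cite[Theorem 6.33]{CC}, there is a cutoff function
$\chi : X \rightarrow [0,1]$, supported in $B(x,1)$ and equal to one on
$B(x,\frac12)$, with $|\triangle \chi| \le C(m)$. Then
\begin{align*}
m (2v)^{-1/m} \: \nu \left( B \left( x,\tfrac12 \right) \right) - mv
& \le \int_X \chi \: \tr_\eta dd^c \psi \: d\nu
= \int_X (\psi - c_\psi) \: \tr_\eta dd^c \chi \: d\nu \\
& \le C \int_{B(x,1)} |\psi - c_\psi| \: d\nu \le C v \log(C/v).
\end{align*}
The last step uses (\ref{twosided}) and Jensen's inequality on $B(x,1)$. By
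Bishop-Gromov, $\nu(B(x,\frac12)) \ge v/C$. Hence
$v^{-1/m} \le C \log(C/v)$, which bounds $v$ from below.

Thus every unit ball has a definite fraction of the total volume. This bounds
the number of disjoint unit balls centered on a minimal geodesic, and so bounds
the diameter.
\end{proof}

\section{Fano fibrations} \label{sect4}

\subsection{Descent of controlled pairs}

\begin{proposition} \label{descent}
Let $\pi : X \rightarrow Y$ be a Fano fibration and let $(\theta,\mu)$ be an
$(A,a,b)$-controlled pair on $X$. Suppose that
$[\theta] - t c_1(X) = \pi^* \beta'$, where $t > 0$ and $\beta'$ is a K\"ahler
class. Then there is some $\theta' \in \beta'$ so that $(\theta', \pi_* \mu)$
is $(A',a',\sqrt{b})$-controlled, with
\begin{equation} \label{constants}
A' = \frac{A}{1+At}, \qquad a' = \frac{\min(a,A)}{2(1+At)}.
\end{equation}
\end{proposition}
\begin{proof}
By the $\partial \overline{\partial}$-lemma, we can write
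\begin{equation} \label{u}
\theta - t \Ric(\mu) = \pi^* \theta' + dd^c u
\end{equation}
with $\theta' \in \beta'$ and $u \in C^\infty(X)$. For any $v \in C^\infty(Y)$,
we can replace $(\theta', u)$ by $(\theta' - dd^c v, u + \pi^* v)$. We use this
freedom to arrange that
\begin{equation} \label{normal}
\pi_* \left( e^{-A'u} \mu \right) = \pi_* \mu.
\end{equation}

From (\ref{u}) and (\ref{constants}),
\[
\Ric \left( e^{-A'u} \mu \right) + A' \pi^* \theta' =
(1 - A't) \Ric(\mu) + A' \theta = \frac{\Ric(\mu) + A\theta}{1+At} \ge 0.
\]
On a coordinate ball in $Y$, write $\theta' = dd^c \phi'$. Dividing
$e^{-A'(u + \pi^* \phi')} \mu$ by the coordinate volume form of the ball gives
a metric on $-K_{X/Y}$ with nonnegative curvature. By (F2) and (\ref{normal}),
$\Ric(\pi_* \mu) + A' \theta' \ge 0$. This is (\ref{c1}).

Now let $\psi$ be $\theta'$-psh, and put $w = \pi^* \psi - u$. From (\ref{u})
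and (\ref{c1}),
\[
dd^c w \ge - \theta + t \Ric(\mu) \ge - (1+At) \theta,
\]
so $w/(1+At)$ is $\theta$-psh. By (\ref{normal}), {\em every} fiber contains a
point where $u \le 0$. Hence $\sup w \ge \sup \psi$, and
\[
\sup \psi - \pi^* \psi \le (\sup w - w) - u.
\]
It follows that
\[
\int_Y e^{a'(\sup \psi - \psi)} \: d(\pi_* \mu) \le
\left( \int_X e^{2a'(\sup w - w)} \: d\mu \right)^{\frac12}
\left( \int_X e^{-2a'u} \: d\mu \right)^{\frac12}.
\]
The first integral on the right is at most $b$, by (\ref{c2}). The second is at
most one, because $2a' \le A'$ and $\int_X e^{-A'u} \: d\mu = 1$.
\end{proof}

\subsection{Smoothness of contractions}

When the tangent bundle is nef, the smoothness of Mori contractions is due to
Demailly-Peternell-Schneider \cite{DPS} and Sol\'a Conde-Wi\'sniewski
\cite{SW}. We need a version that only involves curves of bounded degree.

\begin{proposition} \label{smooth}
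Let $f : X \rightarrow Y$ be as in (F1), with $\dim X \le n$. Suppose that
every map $\C P^1 \rightarrow X$ that is contracted by $f$, and has degree at
most $N(n)$, is free. Then $Y$ is smooth and $f$ is a Fano fibration.
\end{proposition}
\begin{proof}
On each fiber of $f$, the class $t c_1(X)$ equals $\beta$. Hence $-K_X$ is
ample on each fiber. A curve is contracted exactly when $\alpha$ vanishes on
it, so deformations of contracted curves are contracted. By (F1) there is a
contracted rational curve of degree at most $2n$. It is free, so its
deformations cover an open set. Therefore $e = \dim X - \dim Y$ is positive.
Let $Y^\circ$ be the set of smooth points of $Y$ that are regular values of
$f$, and put $X^\circ = f^{-1}(Y^\circ)$. The fibers in $X^\circ$ are Fano.

Define a {\em chain} to be a finite sequence $(u_1, \ldots, u_l)$ of contracted
maps $\C P^1 \rightarrow X$, each of degree at most $N$ and possibly constant,
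with $u_i(\infty) = u_{i+1}(0)$. Since the maps are free, the chains form a
complex manifold ${\mathcal C}$ with countably many components, and the
endpoint maps $s_0 = u_1(0)$ and $s_1 = u_l(\infty)$ are submersions from
${\mathcal C}$ to $X$. On the dense open set $s_0^{-1}(X^\circ)$, the map
$(s_0,s_1)$ takes values in the manifold $X^\circ \times_{Y^\circ} X^\circ$.
Hence its rank is at most $\dim X + e$ everywhere.

Let $Z$ be the closure of $X^\circ \times_{Y^\circ} X^\circ$ in $X \times X$. By
(F3), a general pair in $Z$ is joined by a contracted rational curve of degree
at most $N$. These curves have bounded area. Their limits are connected unions
of contracted rational curves, each of degree at most $N$. Thus every pair in
$Z$ is joined by a chain.

Fix $x \in X$. The fiber of $Z$ over $x$ has dimension at least $e$, so the
restriction of $s_1$ to $s_0^{-1}(x)$ has rank at least $e$ at some chain $c$.
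Then $(s_0,s_1)$ has the maximal rank $\dim X + e$ near $c$. Its image is a
germ $\Sigma$ of a submanifold of $X \times X$ at $(x,y)$, where $y = s_1(c)$.
Both projections of $\Sigma$ to $X$ are submersions.

Choose a germ $T$ of a codimension-$e$ submanifold at $y$, transverse to the
fiber of $\Sigma$ over $x$. Then $\Sigma \cap (X \times T)$ is the graph of a
submersion $q$ from a neighborhood of $x$ to $T$, and $f = f \circ q$. The
kernel of $dq$ has rank $e$, and agrees with the kernel of $df$ on $X^\circ$.
As $x$ was arbitrary, the fibration of $X^\circ$ extends to a nonsingular
foliation of $X$. Its leaves lie in fibers of $f$.

By (F4), all leaves are compact with finite holonomy. The normal bundle of a
leaf is flat, so the real first Chern class of the leaf is the restriction of
$c_1(X)$. Thus each leaf is Fano, hence simply connected, and has trivial
holonomy. It follows that the leaf space $Y'$ is a compact complex manifold and
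that $p : X \rightarrow Y'$ is a submersion. Integrating the $(e+1)$-st power
of a K\"ahler form over the fibers of $p$ gives a K\"ahler class $\gamma$ on
$Y'$.

Each of the rational curves in (F1) is free, so it deforms into $X^\circ$,
where it lies in a leaf. Hence $p^* \gamma$ vanishes on the face spanned by
these curves, and $p$ contracts every curve that $f$ contracts. The fibers of
$f$ are connected and projective, so $p$ is constant on them. The induced
holomorphic map $Y' \rightarrow Y$ is therefore bijective. As $Y$ is normal, it
is an isomorphism.
\end{proof}

The hypothesis of Proposition \ref{smooth} will be checked by lifting curves.

\begin{lemma} \label{lift}
Let $\pi : X \rightarrow Y$ be a Fano fibration with fibers of dimension $e$.
Any holomorphic map $u : \C P^1 \rightarrow Y$ has a lift $\widetilde{u}$ with
$c_1(X) \cdot \widetilde{u} \le c_1(Y) \cdot u + e$.
\end{lemma}
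\begin{proof}
The pullback $W \rightarrow \C P^1$ is projective, and has a section by (F3).
Choose a section of least degree with respect to an ample class on $W$. Let $l$
be the degree of its normal bundle. Its deformations that fix two points form a
space of dimension at least $l - e$. If $l > e$ then by bend-and-break
\cite[Chapter II.5]{Kollar}, it degenerates to the union of a section and some
vertical curves. This contradicts minimality. Hence $l \le e$, and
$l = c_1(X) \cdot \widetilde{u} - c_1(Y) \cdot u$.
\end{proof}

\subsection{A volume inequality}

Write $c_1(X/Y) = c_1(X) - \pi^* c_1(Y)$. The next proof uses Viehweg's fiber
product trick \cite{Viehweg}, in the way that Codogni and Patakfalvi applied it
to Fano families \cite{CP}. For related volume bounds in the projective
setting, see \cite{Birkar}.

\begin{proposition} \label{volume}
Let $\pi : X \rightarrow Y$ be a Fano fibration with $\dim X = n$ and
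$\dim Y = m$. Suppose that $\gamma \in H^{1,1}(Y)$ and
$\alpha = c_1(X/Y) + \pi^* \gamma$ are nef. Then for $0 \le i \le n$,
\[
\alpha^i \cdot \pi^* \gamma^{n-i} \le C(n) \: \gamma^m.
\]
\end{proposition}
\begin{proof}
Let $F$ be a fiber. Put $e = n-m$ and $V = c_1(F)^e$. By (F3), $V \le C(n)$,
which settles the case $m = 0$. Suppose that $m > 0$.

If $\kappa$ is a K\"ahler class on $Y$ then $\alpha + s \pi^* \kappa$ is
K\"ahler for large $s$. Since $\alpha$ is nef, the same holds for all $s > 0$.
By continuity, we can assume that $\alpha$ and $\gamma$ are K\"ahler. Represent
$\gamma$ by a K\"ahler form, denoted the same way. Then $-K_{X/Y}$ has a smooth
metric $h$ with curvature at least $-\pi^* \gamma$.

By (F3), a bounded multiple of $-K_F$ is very ample and has bounded degree.
This bounds the Lelong numbers of the closed positive currents in $c_1(F)$. By
the uniform version of Skoda's integrability theorem \cite{Tian,Demailly},
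there is some $\tau = \tau(n) \in (0,1)$ so that for all $l \ge 1$ and all
nonzero $\sigma \in H^0(F, -lK_F)$,
\begin{equation} \label{alpha}
\int_F |\sigma|^{-2\tau/l} \le C_F \: (\sup |\sigma|)^{-2\tau/l}.
\end{equation}
It follows that $|s|^{-2\tau/l}$ is integrable for every $r \ge 1$ and every
nonzero section $s$ of $-lK_{F^r}$. Indeed, choose $x_1 \in F$ with
$s(x_1, \cdot) \not\equiv 0$. Applying (\ref{alpha}) in the first variable
bounds the integral by $C_F \int_{F^{r-1}} |s(x_1,\cdot)|^{-2\tau/l}$, and we
can use induction on $r$.

For large $l$, let $E_l = \pi_*(-lK_{X/Y})$, a vector bundle of some rank $r$.
Let $X^r \rightarrow Y$ be the $r$-fold fiber product. The inclusion
$\det E_l \rightarrow E_l^{\otimes r}$ gives a section $s$ of
$-lK_{X^r/Y} \otimes (\det E_l)^{-1}$ that is not identically zero on any
fiber. Choose a smooth metric on $\det E_l$, with curvature $\lambda$. Together
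with $s$, it defines a singular metric $h_s$ on $-K_{X^r/Y}$, with curvature at
least the pullback of $\lambda/l$.

The metric $(h^{\boxtimes r})^{1-\tau} h_s^{\tau}$ is integrable on every
fiber. Its curvature is at least the pullback of
$\frac{\tau}{l} \lambda - (1-\tau) r \gamma$. Apply (F2) locally on $Y$, after
twisting by a potential for this form. The conclusion is that
$(1-\tau) r \gamma - \frac{\tau}{l} c_1(E_l)$ is pseudoeffective. In particular,
\begin{equation} \label{degree}
c_1(E_l) \cdot \gamma^{m-1} \le \frac{lr}{\tau} \: \gamma^m.
\end{equation}
By Kodaira vanishing and Grothendieck-Riemann-Roch,
\[
r = \frac{l^e}{e!} V + O(l^{e-1}), \qquad
c_1(E_l) = \frac{l^{e+1}}{(e+1)!} \: \pi_* \left( c_1(X/Y)^{e+1} \right) + O(l^e).
\]
Put $s_i = \alpha^i \cdot \pi^* \gamma^{n-i}$. Then $s_i = 0$ for $i < e$, and
$s_e = V \gamma^m$. Letting $l \rightarrow \infty$ in (\ref{degree}) gives
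\[
s_{e+1} = \pi_* \left( c_1(X/Y)^{e+1} \right) \cdot \gamma^{m-1} + (e+1) s_e
\le (e+1)(1 + \tau^{-1}) s_e.
\]
By the Khovanskii-Teissier inequalities, the positive sequence
$s_e, \ldots, s_n$ is log-concave. Hence $s_i \le s_e (s_{e+1}/s_e)^{i-e}$,
which proves the proposition.
\end{proof}

\section{Removing the collapse} \label{sect5}

We now prove Theorem \ref{main}. Let $\Theta$ be the curvature of $TM$,
normalized so that its trace is $\Ric(\omega)$. Since $BK \ge -1$, there is
some $\Lambda_0 = \Lambda_0(n) > 0$ for which
\begin{equation} \label{griffiths}
\Theta + \Lambda_0 \: \omega \otimes \mathrm{Id} \ge 0
\end{equation}
in the sense of Griffiths. Put $A_0 = n \Lambda_0 + 1$. Fix
$\delta = \delta(n) \in (0,1)$ with
\begin{equation} \label{delta}
\Lambda_0 \: \delta \: (n+1)(N+n) < 1.
\end{equation}

\subsection{Construction of the tower}

We run the minimal model program with scaling of $[\omega]$, for as long as its
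steps are short. Put $X_0 = M$ and $\beta_0 = [\omega]$. Suppose that we have
constructed Fano fibrations $\pi_i : X_i \rightarrow X_{i+1}$ for $i < j$,
along with K\"ahler classes $\beta_i$ and numbers $t_i \in (0,\delta]$, so that
\begin{equation} \label{step}
\beta_i - t_i c_1(X_i) = \pi_i^* \beta_{i+1}.
\end{equation}
If $X_j$ is a point, or if $\beta_j - \delta c_1(X_j)$ is K\"ahler, then we
stop and put $k = j$. Otherwise, let $t_j \in (0,\delta]$ be the first value of
$t$ for which $\beta_j - t c_1(X_j)$ is not K\"ahler. Then (F1) gives a
contraction $\pi_j : X_j \rightarrow X_{j+1}$ and a K\"ahler class
$\beta_{j+1}$ satisfying (\ref{step}).

\begin{lemma}
The map $\pi_j$ is a Fano fibration.
\end{lemma}
\begin{proof}
Let $u_j : \C P^1 \rightarrow X_j$ be contracted by $\pi_j$, with degree at
most $N$. Then $\beta_j \cdot u_j \le \delta N$. Using Lemma \ref{lift}, we
lift it successively to maps $u_i : \C P^1 \rightarrow X_i$ of degree at most
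$N+n$. From (\ref{step}),
\[
[\omega] \cdot u_0 = \beta_j \cdot u_j + \sum_{i<j} t_i \: c_1(X_i) \cdot u_i
\le \delta (n+1)(N+n).
\]
By (\ref{griffiths}) and (\ref{delta}), every quotient line bundle of
$u_0^* TM$ has degree greater than $-1$. The degree is an integer, so
$u_0^* TM$ is nef. Its quotient $u_j^* TX_j$ is then also nef, and Proposition
\ref{smooth} applies.
\end{proof}

The dimension drops at each step, so the construction stops with $k \le n$. Put
$B = X_k$ and $m = \dim B$.

\subsection{The metric on the base}

By Proposition \ref{skoda} and (\ref{griffiths}), the pair
$(\omega, \omega^n/\int_M \omega^n)$ is $(A_0,a,b)$-controlled. Applying
Proposition \ref{descent} repeatedly, each $X_j$ has an
$(A_j,a_j,b_j)$-controlled pair in the class $\beta_j$. Here
\[
A_{j+1}^{-1} = A_j^{-1} + t_j,
\]
so $(A_0^{-1} + n)^{-1} \le A_j \le A_0$. The numbers $a_j^{-1}$ and $b_j$ are
bounded in terms of $n$ and $D$. If $m > 0$ then Proposition \ref{metric} gives
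a K\"ahler form in $A_k \beta_k$ with Ricci curvature bounded below and bounded
diameter. Let $\omega_B$ be its multiple by a universal constant, chosen to
make the Ricci curvature at least $-1$. This proves part (1) of Theorem
\ref{main}. By Bishop's inequality,
\begin{equation} \label{bishop}
\beta_k^m \le C.
\end{equation}

By (\ref{c1}), the class $\rho_j = c_1(X_j) + A_j \beta_j$ is nef. Together
with the stopping rule, this gives
\begin{equation} \label{c1B}
- A_0 \beta_k \le c_1(B) \le \delta^{-1} \beta_k.
\end{equation}
Also $\pi_j^* \beta_{j+1} = (1 + A_j t_j) \beta_j - t_j \rho_j \le
(1 + A_0) \beta_j$. This proves part (3).

\subsection{Chern numbers}

From (\ref{step}),
\begin{equation} \label{rho}
\frac{\rho_j}{1 + A_j t_j} = c_1(X_j) + A_{j+1} \pi_j^* \beta_{j+1} =
c_1(X_j/X_{j+1}) + \pi_j^* \rho_{j+1}.
\end{equation}
Applying Proposition \ref{volume} at each step, and then (\ref{c1B}), gives
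\begin{equation} \label{volB}
\rho_0^n \le C \rho_k^m \le C \beta_k^m \le C \vol(B,\omega_B).
\end{equation}

The class $\rho_0$ is represented by $\rho = \Ric(\omega) + A_0 \omega$, which
is the sum of $\omega$ and the trace of the left-hand side of
(\ref{griffiths}). Hence $\rho \ge \omega$, and for every unit vector $v$ we
have
\[
- \Lambda_0 \rho \le \langle \Theta v, v \rangle \le \rho
\]
as $(1,1)$-forms. By polarization, the entries of $\Theta$ in a unitary frame
of $TM$ have $\rho$-norm at most $C(n)$. Chern-Weil theory now bounds every
Chern number of $M$ by $C(n) \int_M \rho^n$. With (\ref{volB}), this proves
part (2) and completes the proof of Theorem \ref{main}. \qed

\begin{remark}
Consider a sequence in ${\mathcal M}^*(n,D)$. Its Gromov-Hausdorff limit need
not be a complex space. By Theorem \ref{main}, however, the bases
$(B,\omega_B)$ are noncollapsed. By \cite[Theorem 1.6]{DL}, a subsequence of
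them converges to a compact normal complex space.
\end{remark}

\section{Finiteness} \label{sect6}

\subsection{Proof of Theorem \ref{fin}}

A nonzero Chern number has absolute value at least one, so
$\vol(B,\omega_B) \ge C^{-1}$. Part (1) follows from (F6) and (F3). The fibers
are simply connected, so $\pi_1(M) = \pi_1(B)$, which gives part (2).

By part (1), the base and the fibers have Morse functions with boundedly many
critical points. The pullback of a Morse function under $\pi_j$ is a Morse-Bott
function whose critical manifolds are fibers. Perturbing it near each of them,
by a Morse function on the fiber, gives part (3) by induction.

For part (4), all of the $X_j$ are simply connected. Suppose that the ranks and
the torsion orders of $H^*(X_{j+1};\Z)$ are bounded. Then the same is true for
the $E_2$-term of the Leray-Serre spectral sequence of $\pi_j$. The
differentials vanish rationally \cite{Deligne}, so their images are torsion.
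Hence neither the rank nor the order of the torsion increases from one page to
the next. Both are therefore bounded for $H^*(X_j;\Z)$, and part (4) follows by
induction. \qed

\subsection{Polarized bases}

\begin{proposition} \label{polarized}
Let $M \in {\mathcal M}(n,D)$. Suppose that $B$ is a point, or has an ample
line bundle $H$ with $H^m \le d$ and $\beta_k \cdot H^{m-1} \le d$. Then $M$
lies in a bounded family of projective manifolds that depends only on $n$, $D$
and $d$.
\end{proposition}
\begin{proof}
Suppose first that $m > 0$. By (\ref{c1B}) and (F5), after increasing $d$ we
can assume that $H$ is very ample. Let $p : B \rightarrow \C P^m$ be a finite
linear projection, and let $\eta \in \beta_k$ be a K\"ahler form. A local
potential of $p_* \eta$ is obtained by summing local potentials of $\eta$ over
the fibers of $p$, and is continuous. Thus $p^* p_* \eta - \eta$ has continuous
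local potentials and puts no mass on analytic sets. Away from the preimage of
the branch locus, it is the sum of the contributions of the other sheets. Hence
it is a closed positive current with continuous potentials, and its class
$(\beta_k \cdot H^{m-1}) H - \beta_k$ is nef \cite{Demailly}.

A bounded multiple $L_k$ of $H$ therefore satisfies $L_k \ge \beta_k$. If
$m = 0$, let $L_k$ be trivial. Fix an integer $\ell \ge A_0 + 1$ and put
\[
L_j = - K_{X_j} + \ell \: \pi_j^* L_{j+1}.
\]
We show by descending induction that $L_j$ is ample, has bounded volume, and
satisfies
\begin{equation} \label{induct}
\beta_j \le L_j, \qquad - A_0 L_j \le c_1(X_j) \le C L_j.
\end{equation}
For $j = k$ this follows from (\ref{c1B}).

For $j < k$, equation (\ref{rho}) shows that
$c_1(X_j) + A_0 \pi_j^* L_{j+1}$ is nef. Since $-K_{X_j}$ is relatively ample
and $\ell > A_0$, it follows that $L_j$ is ample. The class
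\[
L_j - \beta_j = (1-t_j) c_1(X_j) + \pi_j^* (\ell L_{j+1} - \beta_{j+1})
\]
is nef, because $\ell \ge A_0 + 1$. The remaining inequalities in
(\ref{induct}) hold because $\rho_j$ and $L_j - c_1(X_j)$ are nef. Finally,
$L_j = c_1(X_j/X_{j+1}) + \pi_j^* \gamma$ with
$\gamma = c_1(X_{j+1}) + \ell L_{j+1}$, and $0 \le \gamma \le C L_{j+1}$.
Proposition \ref{volume} then bounds the volume of $L_j$.

Thus $L_0^n$ and $|K_M \cdot L_0^{n-1}|$ are bounded, and (F5) applies.
\end{proof}

\subsection{Proof of Theorem \ref{full}}

A bounded family contains finitely many deformation classes of smooth members.
If $B$ is a point then Proposition \ref{polarized} applies directly, so we
assume that $m > 0$.

(1). Let $H$ be whichever of $\pm K_B$ is ample. By (\ref{c1B}),
$H \le C \beta_k$. Then (\ref{bishop}) bounds $H^m$ and
$\beta_k \cdot H^{m-1}$, and Proposition \ref{polarized} applies.

(2). As $b_2(B) = 1$, the manifold $B$ is projective. Let $H$ be an ample
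generator of $H^2(B;\Z)$ modulo torsion. The number $H^m$ is a topological
invariant, so it is bounded by Theorem \ref{fin}(1). We have $\beta_k = sH$,
and (\ref{bishop}) bounds $s$. Again Proposition \ref{polarized} applies.

(3). If $k = 0$ then $M = B$, and we use Theorem \ref{fin}(1). If $k > 0$ then
$b_2(B) < b_2(M)$, and we use part (2).

(4). If $m = 3$ then $M = B$. If $m = 1$ then part (2) applies. Suppose that
$m = 2$. Then $M$ is a $\C P^1$-bundle over $B$, and so is diffeomorphic to the
sphere bundle of an oriented $3$-plane bundle $\xi$. The Euler class of the
vertical tangent bundle is $c_1(M/B)$, whose square is the pullback of
$p_1(\xi)$. Hence
\[
c_1(M/B)^3 = 2 \: p_1(\xi)[B].
\]
By (\ref{rho}), $c_1(M/B)$ is the difference of the nef classes
$\rho_0/(1 + A_0 t_0)$ and $\pi_0^* \rho_1$. All of their mixed intersection
numbers are bounded, by Proposition \ref{volume}, (\ref{bishop}) and
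(\ref{c1B}). Thus $p_1(\xi)[B]$ is bounded. There are finitely many oriented
diffeomorphism types for $B$. Over each of them, $\xi$ is determined by
$w_2(\xi)$ and $p_1(\xi)$ \cite{DW}. This leaves finitely many possibilities
for $M$. \qed

\begin{remark} \label{open}
Two things separate these results from the finiteness of all of
${\mathcal M}(n,D)$. First, if every Chern number vanishes then $B$ may be
collapsed. One expects the collapse to be along tori, but we have not shown
this. Second, when $B$ is noncollapsed but has no polarization of bounded
degree, we have not bounded the twisting of the fibrations in general. For the
second point it would suffice to prove a converse of Proposition \ref{descent},
producing a uniformly controlled pair on the total space in a class for which
the fibers have a definite size.
\end{remark}

\end{document}
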